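# Positive operators without invariant subspaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We disprove the conjecture that every positive operator on an infinite-dimensional Banach lattice has a non-trivial closed invariant subspace. A single positive quasinilpotent operator is a counterexample on all the spaces $L^p[0,1]$, $1\le p<\infty$. On each $\ell^p$, $1\le p<\infty$, and on $c_0$, we construct a counterexample given by a matrix with non-negative entries.

## 1. Introduction

Call an operator *transitive* if its only closed invariant subspaces are $\{0\}$ and the whole space. The word *positive* is always meant in the lattice sense. Abramovich, Aliprantis and Burkinshaw conjectured that no positive operator on an infinite-dimensional Banach lattice is transitive; see [3] and [1, Chapter 10].

**Results in favour of the conjecture.** By a theorem of M. G. Krein, it holds on $C(K)$-spaces (see [1]). It holds on $\ell^p$ for operators that are locally quasinilpotent at a non-zero positive vector [2]. On general Banach lattices the main results involve compactness. They run from de Pagter's theorem [8] through [3, 9] to Gao [11]. Gao showed that a positive operator has a non-trivial closed invariant ideal if it semi-commutes with a non-zero compact positive operator that is locally quasinilpotent at a non-zero positive vector.

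**Known examples.** There are positive operators without non-trivial closed invariant ideals, even quasinilpotent ones [17], and positive operators without non-trivial closed invariant sublattices [13]. Transitive operators were constructed by Enflo [10], and by Read on $\ell^1$ and $c_0$ [15, 16]. Troitsky [20] showed that the modulus of Read's operator has an eigenvector, and Sirotkin [19] modified Read's operator to bring it close to being positive. In December 2026 a transitive operator was constructed on Hilbert space [7] (see also [4]). Quasinilpotent examples followed on Hilbert space [21] and on reflexive $L^p$ spaces [22].

To my knowledge, no positive transitive operator was known on any infinite-dimensional Banach lattice. We prove the following, for both real and complex scalars.

**Theorem A.** *There is a positive operator on $L^1[0,1]$ that restricts to a bounded, quasinilpotent, transitive operator on $L^p[0,1]$ for every $1\le p<\infty$. The same holds on every separable rearrangement-invariant space on $[0,1]$.*

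**Theorem B.** *On each $\ell^p$, $1\le p<\infty$, and on $c_0$, there is a bounded transitive operator whose matrix in the standard basis has non-negative entries. The operator on $\ell^1$ can be taken to be the adjoint of the one on $c_0$.*

Theorem A shows that the theorem of [2] fails on $L^p$. It also shows that without compactness the hypotheses of Gao's theorem do not even give an invariant subspace.

The theorems are sharp in two respects. Krein's theorem excludes $p=\infty$. Also, the operators of Theorem B cannot be quasinilpotent: a transitive non-negative matrix is irreducible, so some power has a positive diagonal entry.

**Method and credit.** The general plan of coupling finite blocks while preserving polynomial separation is due to [7]. A dyadic tower also underlies OpenAI's solution of the hyperinvariant subspace problem (see [23]). I know these recent works only from excerpts and descriptions, and Sections 2 and 3 may overlap with them in technique. No result from them is used.

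For Theorem A we carry out the coupling with positive matrices and positive monomials. Theorem B needs three further ingredients:

- a similarity that restores positivity at the cost of one new eigenvalue (Lemma 2);
- a way to absorb that eigenvalue at the next stage (Lemma 3);
- a nonlinear transitivity argument in a dyadic Besov model of $\ell^p$ (Lemma 6 and Section 5).

**Conventions.** The operators we construct are real. We prove transitivity over $\mathbb C$, which implies it over $\mathbb R$. Real spaces are complexified without comment when we consider vectors, polynomials and the algebras $\mathcal A(\cdot)$ below. A real matrix has the same norm on real and complex $\ell^p$.

Both constructions are inductive. At stage $n\ge1$ we choose $\varepsilon_n>0$, depending on what has been built so far. The step from $n$ to $n+1$ is then made with tolerance
$$\delta_n=2^{-n}\min(2^{-n},\varepsilon_1,\dots,\varepsilon_n).$$
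Thus $\delta_n\le4^{-n}$ and $\sum_{k\ge n}\delta_k\le\varepsilon_n$.

## 2. Positive coupling of Jordan blocks

For an operator $B$ on a finite-dimensional space, let $\Pi_B$ be the Riesz projection onto its generalized kernel, and put
$$\mathcal A(B)=\operatorname{span}\{B^k\Pi_B:k\ge1\}.$$
We say that $B$ is *unicellular at $0$* if it has exactly one Jordan block with eigenvalue $0$.

A *weighted shift* with respect to an ordered basis $g_0,\dots,g_{h-1}$ is an operator $J$ with $Jg_i=w_ig_{i+1}$, where $w_i>0$, and $Jg_{h-1}=0$. After rescaling the basis, $J$ is multiplication by $t$ on $\mathbb C[t]/(t^h)$. This gives two facts.

**(F1)** If $g_i$ is the first basis vector occurring in $u\neq0$, then $\mathcal A(J)u=\operatorname{span}\{g_j:j>i\}$.

**(F2)** If $f(t)=t+(\text{higher terms})$, then $f(J)$ is a single nilpotent Jordan block, $\mathcal A(f(J))=\mathcal A(J)$, and $f(J)^k$ has range $\operatorname{span}\{g_j:j\ge k\}$.

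**Lemma 1.** *Let $N_1,\dots,N_r$ be weighted shifts on $E_1,\dots,E_r$. There are $l\ge0$ and an ordering of the natural basis of $E=E_1\oplus\dots\oplus E_r\oplus\mathbb R^l$, both depending only on the dimensions, with the following properties.*

1. *The basis of $E_i$ precedes that of $E_{i+1}$, and its positions depend only on $\dim E_1,\dots,\dim E_i$.*
2. *For every $\delta>0$ and every norm on the operators on $E$, there are a weighted shift $J$ on $E$ and monomials $q_i$ with*
$$\|q_i(J)-N_i\|<\delta\qquad(1\le i\le r).$$
*Here $N_i$ is extended by zero, $q_1(t)=t$, and $q_i(t)=c_it^{k_i}$ with $c_i>0$ and $k_i\ge2$ for $i\ge2$.*

*If $r\geq 2$ and $\dim E_r\ge2$, then $l\ge1$.*

**Proof.** For $r=1$ take $J=N_1$. Suppose that $J_0$, acting on a space of dimension $h$, works for the first $r-1$ blocks. Put $k=h+1\ge2$, so that $J_0^k=0$. Let $f_0,\dots,f_{m-1}$ be the basis of $E_r$, with $N_rf_j=w_jf_{j+1}$.

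Insert $k-1$ new basis vectors between consecutive $f_j$. This gives a list $g_0,\dots,g_{k(m-1)}$ with $g_{kj}=f_j$. For $\theta,s>0$ put
$$d_{kj}=w_0\cdots w_{j-1},\qquad d_{kj+a}=\theta^j\quad(0<a<k),$$
and let $R$ be the weighted shift $Rg_i=s(d_{i+1}/d_i)g_{i+1}$. Then $s^{-k}R^k$ agrees with $N_r$ on $E_r$, and it sends each inserted $g_i$ to $\theta g_{i+k}$ or to $0$.

First choose $\theta$ so small that $s^{-k}R^k$ is close to $N_r$. Then choose $s$ so small that $q_1(R),\dots,q_{r-1}(R)$ are close to zero, and put $q_r(t)=s^{-k}t^k$. All the required strict inequalities hold for $J_0\oplus R$. They persist when we join the last basis vector for $J_0$ to $g_0$ with a sufficiently small positive weight. ∎

## 3. Proof of Theorem A

### 3.1. Matrices acting on functions

Let $\Omega_n=[0,1-2^{-n})$. We define partitions $\mathcal P_n$ of $\Omega_n$ into $m_n$ intervals. Let $\mathcal P_1$ consist of two equal intervals. Given $\mathcal P_n$, let $l\ge1$ be the number given by Lemma 1 for two blocks of dimension $m_n$. Then $\mathcal P_{n+1}$ consists of the left halves of the members of $\mathcal P_n$, their right halves, and $l$ equal intervals filling $\Omega_{n+1}\setminus\Omega_n$. The mesh tends to zero.

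Put $K_n=\mathbb C^{\mathcal P_n}$, so that $K_{n+1}=K_n\oplus K_n\oplus\mathbb C^l$. For $u,v\in K_n$ put
$$[u,v]=\sum_I|I|u_Iv_I,\qquad |u|=\sum_I|I|\,|u_I|.$$
For $n\ge2$, let $|u|_+$ and $|u|_-$ be the last sum restricted to the left halves and to the right halves, respectively.

Let $\phi_I:[0,1)\to I$ be the increasing affine bijection. For $x\in L^1[0,1]$ put $x^{(n)}(s)=(x(\phi_I(s)))_{I\in\mathcal P_n}$.

A *field of level $n$ and depth $d$* is a function $A$ from $[0,1)$ to the operators on $K_n$ that is constant on dyadic intervals of length $2^{-d}$. It acts on functions by
$$(Ax)^{(n)}(s)=A(s)x^{(n)}(s),\qquad Ax=0\ \text{ off }\Omega_n.$$
We regard matrices as constant fields. A non-negative matrix then acts as a positive operator.

Let $\|\cdot\|_*$ be the maximum of the operator norms on $L^1$ and $L^\infty$. Then $\|A\|_*=\max_s\|A(s)\|_*$. The operator $A$ is also given by the field
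$$s\longmapsto A(s/2)\oplus A((1+s)/2)\oplus0,\tag{3.1}$$
which has level $n+1$ and depth $\max(d-1,0)$.

### 3.2. The construction

We construct weighted shifts $J_n$ on $K_n$, for suitable orderings of $\mathcal P_n$, and matrices $T_n=f_n(J_n)$. Here $f_n(t)=t+(\text{higher terms})$ has non-negative coefficients. For $n\ge2$, the left halves will precede the right halves in the ordering. Write $\mathcal A_n=\mathcal A(J_n)=\mathcal A(T_n)$.

Start with any weighted shift $J_1=T_1$ and with $\varepsilon_1=1$.

*Choice of $\varepsilon_n$ for $n\ge2$.* Put
$$\sigma_n(u,v)=\sup\{|[Au,v]|:A\in\mathcal A_n,\ \|A\|_*\le1\}.$$
By (F1), $\sigma_n(u,v)>0$ whenever $|u|_+|v|_->0$. By compactness and homogeneity there is $C_n$ with
$$|u|_+|v|_-\le C_n\sigma_n(u,v)+\tfrac1n|u||v|\qquad(u,v\in K_n).\tag{3.2}$$
Choose $\varepsilon_n$ so small that $C_n(e^{\varepsilon_n}-1)\le1/n$, and that $\|S-T_n\|_*\le\varepsilon_n$ implies
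$$\|S^{m_n}\|_*\le n^{-m_n},\qquad \|g(S)-g(T_n)\|_*\le\tfrac1n\|g(T_n)\|_*\tag{3.3}$$
for all polynomials $g$ with $g(0)=0$ and $\deg g<m_n$. This is possible because $T_n^{m_n}=0$ and $g\mapsto g(T_n)$ is a linear bijection from these polynomials onto $\mathcal A_n$.

*The step.* Apply Lemma 1 with $N_1=N_2=J_n$. It gives $J_{n+1}$ and a positive monomial $q$ of degree at least two such that
$$J_{n+1}\approx J_n\oplus0\oplus0,\qquad q(J_{n+1})\approx0\oplus J_n\oplus0,$$
to any prescribed accuracy. Put $f_{n+1}=f_n+f_n\circ q$.

If $g(0)=h(0)=0$, then $g(J_{n+1})+h(q(J_{n+1}))$ approximates $g(J_n)\oplus h(J_n)\oplus0$. So we can arrange that $\|T_{n+1}-T_n\|_*\le\delta_n$ and
$$\operatorname{dist}_*(A\oplus A'\oplus0,\ \mathcal A_{n+1})\le\delta_n\max(\|A\|_*,\|A'\|_*)\qquad(A,A'\in\mathcal A_n).\tag{3.4}$$

Let $T=\lim T_n$. It is positive and $\|T-T_n\|_*\le\varepsilon_n$. By (3.3), $\|T^k\|_*^{1/k}\to0$.

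### 3.3. Transitivity

Let $X$ be a separable rearrangement-invariant space on $[0,1]$. We use two standard facts [14, §2.a]. First, an operator $S$ bounded on $L^1$ and $L^\infty$ acts on $X$ with norm at most $\|S\|_*$. Second, both $X$ and $X^*$ consist of integrable functions, with the pairing $\langle x,y\rangle=\int xy$. In particular, $T$ is bounded and quasinilpotent on $X$.

Suppose $T$ is not transitive on $X$. Then there are unit vectors $x\in X$ and $y\in X^*$ with $\langle T^kx,y\rangle=0$ for all $k\geq0$.

Let $A$ be a field of level $n\geq2$ with values in the unit ball of $\mathcal A_n$. Apply (3.1) and (3.4) repeatedly. Each application lowers the depth until it reaches zero. So for every large $N$ there is a constant field $B_N\in\mathcal A_N$ with
$$\|A-B_N\|_*\le\prod_{k\ge n}(1+\delta_k)-1\le e^{\varepsilon_n}-1.$$
By (3.3) at stage $N$, $|\langle B_Nx,y\rangle|\le\|B_N\|_*/N\to0$. Hence
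$$\Big|\int_0^1[A(s)x^{(n)}(s),y^{(n)}(s)]\,ds\Big|=|\langle Ax,y\rangle|\le e^{\varepsilon_n}-1.\tag{3.5}$$

The matrix $u\mapsto(\sum_I|I|u_I)(1,\dots,1)$ has $\|\cdot\|_*$-norm at most one. Applying it to the modulus of $x$ and pairing with the modulus of $y$ gives
$$\int_0^1|x^{(n)}(s)|\,|y^{(n)}(s)|\,ds\le1.$$
Thus $s\mapsto[\,\cdot\;x^{(n)}(s),y^{(n)}(s)]$ is an integrable function with values in the finite-dimensional space $\mathcal A_n^*$. Dyadic step functions in the unit ball of $L^\infty(\mathcal A_n)$ are norming for $L^1(\mathcal A_n^*)$. So (3.5) gives
$$\int_0^1\sigma_n(x^{(n)}(s),y^{(n)}(s))\,ds\le e^{\varepsilon_n}-1.$$
Integrating (3.2), we obtain
$$\int_0^1|x^{(n)}(s)|_+\,|y^{(n)}(s)|_-\,ds\le\frac2n.\tag{3.6}$$

On the other hand, $|x^{(n)}(\cdot)|_+\to\frac12\|x\|_1$ in $L^1[0,1]$. For continuous $x$ this is the convergence of Riemann sums. The general case follows because the maps $x\mapsto|x^{(n)}(\cdot)|_+$ are $1$-Lipschitz on $L^1$. Likewise $|y^{(n)}(\cdot)|_-\to\frac12\|y\|_1$.

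Pass to a subsequence along which both converge almost everywhere. Fatou's lemma and (3.6) give $\|x\|_1\|y\|_1=0$, a contradiction. Theorem A is proved. ∎

## 4. Lemmas for sequence spaces

Fix $1\le p<\infty$, with conjugate exponent $p'$. Write $\nu(E)$ for the nuclear norm of a real operator $E$, that is, the infimum of $\sum\|y_i\|\|y_i^*\|$ over all representations $E=\sum y_i\otimes y_i^*$.

### 4.1. Restoring positivity

**Lemma 2.** *Given $0<\rho<\lambda$ and $\varepsilon>0$, there is $\delta\in(0,\lambda-\rho)$ with the following property, for every $m$. Let $A\ge0$ act on $\ell_p^m$ with $\|A\|\le\rho$, and let $\nu(E)<\delta$. Then there is an invertible $R$ on $\ell_p^m\oplus_p\mathbb R$ with*
$$\|R^{\pm1}-I\|<\varepsilon,\qquad R\big((A+E)\oplus\lambda\big)R^{-1}\ge0.$$

**Proof.** Write $E=\sum y_i\otimes y_i^*$ with $\|y_i\|=t_i^{1/p}$, $\|y_i^*\|=t_i^{1/p'}$ and $\sum t_i<\delta$. Form, coordinatewise, the column $h=(\sum|y_i|^p)^{1/p}$ and the row $g=(\sum|y_i^*|^{p'})^{1/p'}$, using a maximum if $p'=\infty$. By Hölder's inequality, $|E|\le hg$ entrywise. Also $\|h\|\|g\|<\delta$, so after rescaling we may assume $\|h\|,\|g\|<\sqrt\delta$.

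Put $B=A+E$, $A_1=A+hg$ and $\mu=(\rho+\lambda)/2$. For small $\delta$ define
$$u=(\lambda-B)^{-1}h,\qquad v=g\sum_{k\ge0}(A_1/\mu)^k.$$
Both have norm $O(\sqrt\delta)$, with constants depending only on $\rho$ and $\lambda$. Moreover $v\ge g\geq0$ and $vB\le vA_1\le\mu v$. Set
$$R=\begin{pmatrix}I&0\\-v&1\end{pmatrix}\begin{pmatrix}I&u\\0&1\end{pmatrix}.$$
Direct multiplication gives
$$R\begin{pmatrix}B&0\\0&\lambda\end{pmatrix}R^{-1}=\begin{pmatrix}B+hv&h\\(\lambda-vh)v-vB&\lambda-vh\end{pmatrix}.$$
For small $\delta$ we have $\lambda-vh\ge\mu$, so all four blocks are non-negative. Finally, $\|R^{\pm1}-I\|=O(\sqrt\delta)$. ∎

### 4.2. Absorbing eigenvalues

The next proof exchanges an eigenvector with an approximate eigenvector of a long shift. This device is familiar from the work of Berg [5] and Herrero [12].

**Lemma 3.** *Let $C$ act on a finite-dimensional real normed space $H$, with $\sigma(C)=\{\mu\}$ and $\mu>0$. For every $\eta>0$ there are a finite-dimensional $\ell^p$-space $F$, a matrix $M\ge0$ on $F$, and an operator $C'$ on $H\oplus_pF$ such that:*

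1. *$M$ is within $\eta$ of a diagonal matrix with entries in $[0,\mu]$;*
2. *$\nu(C'-C\oplus M)<\eta$;*
3. *there is a $C'$-invariant decomposition $H\oplus F=E\oplus G$ with $H\subset E$, $G\subset F$, $C'|_E$ nilpotent and $\sigma(C'|_G)\subset(0,\mu]$.*

**Proof.** Let $S$ be the unweighted nilpotent shift on $\ell_p^L$, and let $\tau_i=\min(i,L+1-i)$ for $1\le i\le L$. Put $a=\tau/\|\tau\|_p$ and $a^*=\|\tau\|_p\,\tau^{\mathsf T}/\|\tau\|_2^2$. Then $a^*(a)=1$, both norms are $O(1)$, and
$$\|(S-I)a\|+\|a^*(S-I)\|=O(1/L).$$
On $\mathbb Re\oplus_p\ell_p^L$, with $e^*$ the first coordinate functional, put
$$Q=1\oplus S,\qquad U=I-(e-a)\otimes(e^*-a^*).$$
The operator $U$ is an involution of norm $O(1)$ that exchanges $e$ and $a$. The commutator $QU-UQ$ is a sum of two rank-one operators of norm $O(1/L)$. Hence $\nu(UQU-Q)=O(1/L)$.

Take $0\le t<\mu$ with $\mu-t<\eta/2$. Choose a scaled Jordan basis of $H$ in which $C-t$ is a non-negative matrix of $\ell^p$-norm less than $\eta$. Use this basis to make $H\otimes\mathbb R^L$ an $\ell^p$-space. On it,
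$$M=tI+(C-t)\otimes S$$
is non-negative and within $\eta$ of $tI$.

Identifying $H$ with $H\otimes e$, we have $C\oplus M=tI+(C-t)\otimes Q$. Replace this operator by
$$tI+(C-t)\otimes UQU.$$
The change has nuclear norm $O(1/L)$. The new operator has two complementary invariant subspaces:

- $H\otimes U(\mathbb R^L)$, which contains $H$ and on which the spectrum is $\{t\}$;
- $H\otimes a$, which lies in the new coordinates and on which the spectrum is $\{\mu\}$.

Repeat the operation on the first of these subspaces, leaving its complement alone. After a fixed finite number of steps its eigenvalue is $0$. At each step the constant in $O(1/L)$ depends only on earlier choices, so the total change can be given nuclear norm less than $\eta$. The final $M$ is the direct sum of the matrices added along the way. ∎

**Lemma 4.** *Let $B$ act on a finite-dimensional real space $K$. Suppose that $\sigma(B)\subset[0,\rho]$ and that $B$ is unicellular at $0$. Put $N=B\Pi_B$, and fix a norm on $K\oplus K$. For every $\eta>0$ there are a finite-dimensional $\ell^p$-space $F$, a matrix $M\ge0$ on $F$, and an operator $B'$ on $(K\oplus K)\oplus_pF$ such that:*

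**(a)** *$M$ is within $\eta$ of a diagonal matrix with entries in $[0,\rho]$, and $\nu(B'-B\oplus B\oplus M)<\eta$.*

**(b)** *$\sigma(B')\subset[0,\rho]$, $B'$ is unicellular at $0$, and both $N\oplus0\oplus0$ and $0\oplus N\oplus0$ are within $\eta$ of $\mathcal A(B')$.*

**(c)** *If $E$ is the generalized kernel of $B'$, then for some $m\ge1$,*
$$\Pi_{B'}(u^+,u^-,f)\notin(B')^mE\ \text{ whenever }u^+\ne0,\qquad 0\oplus K\oplus0\subset(B')^{m^2+1}E.$$

**Proof.** Call the two copies $K_+$ and $K_-$. In each copy, apply Lemma 3 with sufficiently small tolerance to every generalized eigenspace with non-zero eigenvalue. This adds coordinates $F_\pm$ and gives invariant decompositions
$$K_\pm\oplus F_\pm=E_\pm\oplus G_\pm,\qquad K_\pm\subset E_\pm,\quad G_\pm\subset F_\pm.$$
The perturbed operator is nilpotent on $E_\pm$ and has spectrum in $(0,\rho]$ on $G_\pm$. Split $E_\pm$ into Jordan blocks: the original block at $0$, and Jordan blocks of the nilpotent parts supplied by Lemma 3.

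We apply Lemma 1 to the following list. First take the blocks of $E_+$. Their positions, counted from $0$, are less than some $m$ that does not depend on the rest of the list. Next take $m^2+1$ new one-dimensional zero blocks. Last take the blocks of $E_-$.

Add all the new coordinates to $F_+\oplus F_-$ to form $F$, and put $M=0$ on them. On the space $E$ of Lemma 1, replace the direct sum of the blocks by $\sum_iq_i(J)$. Leave the operator on $G_+\oplus G_-$ unchanged. This defines $B'$.

The dimensions are fixed before the accuracy in Lemma 1 is chosen, so (a) and (b) follow from that lemma and (F2). If $u^+\ne0$, then $(u^+,u^-,f)$ has a non-zero $E_+$-component, because all the other summands lie in $K_-\oplus F$. The space $K_-\subset E_-$ involves only positions at least $m^2+1$. Now (F2) gives (c). ∎

### 4.3. Two approximation lemmas

**Lemma 5.** *Let $B$ be a matrix with $\sigma(B)\subset[0,1]$, and fix a norm on $\mathcal A(B)$. There is a linear map $A\mapsto f_A$ from $\mathcal A(B)$ to the polynomials such that $f_A(B)=A$ and $\sup_{[0,1]}|f_A|\le\|A\|$.*

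**Proof.** It suffices to represent each element $A$ of a basis by a polynomial that is arbitrarily small on $[0,1]$. Write $A=g(B)$ with $g$ a polynomial. Since $A$ is nilpotent, $g$ vanishes on $\sigma(B)$. Multiplying $g$ by a smooth cutoff gives a uniformly small smooth function that equals $g$ near $\sigma(B)$.

Approximate this function by a polynomial in $C^d[0,1]$, where $d$ is the size of $B$. Then restore the derivatives up to order $d$ on $\sigma(B)$ by adding a small Hermite interpolation polynomial. ∎

The next lemma provides approximate division with an error that is small in *Lipschitz* norm. The cutoff argument at the start of its inductive step is classical in the ideal theory of Lipschitz algebras [18].

**Lemma 6.** *Let $\mathcal L$ be the Banach algebra of complex Lipschitz functions on a compact metric space. Let*
$$\Xi=\xi_0+\xi_1t+\dots+\xi_{h-1}t^{h-1}\in\mathcal L[t]/(t^h).$$
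*If $m\le h$ and $\xi_0,\dots,\xi_{m-1}$ have no common zero, then $t^{m^2}$ belongs to the closed ideal $\mathcal I$ generated by $\Xi$.*

**Proof.** Let $Z_k$ be the common zero set of $\xi_0,\dots,\xi_{k-1}$. We show by induction on $k\le m$ that
$$t^{k(k-1)}f\in\mathcal I\quad\text{for every }f\in\mathcal L\text{ vanishing near }Z_k.\tag{4.1}$$
For $k=0$, the set $Z_0$ is the whole space and there is nothing to prove. The case $k=m$, $f=1$ proves the lemma.

Assume (4.1) for some $k<m$. Put $\zeta=(\xi_0,\dots,\xi_{k-1})$ and
$$\varphi_\varepsilon=\min\big(1,(2-|\zeta|/\varepsilon)_+\big).$$
For $a,b<k$, the function $\xi_a\xi_b\varphi_\varepsilon$ has the form $\varepsilon^2g(\zeta/\varepsilon)$, where $g$ is a fixed bounded Lipschitz function. Its norm in $\mathcal L$ is therefore $O(\varepsilon)$. So $\xi_a\xi_b$ is a limit of functions vanishing near $Z_k$, and $t^{k(k-1)}\xi_a\xi_b\in\mathcal I$.

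Write $\Xi=P+t^kU$, where $P=\sum_{i<k}\xi_it^i$ and $U$ has constant term $\xi_k$. We have shown that $t^{k(k-1)}P^2\in\mathcal I$. Since $t^{2k}U^2-P^2$ is a multiple of $\Xi$, it follows that $t^{k(k+1)}U^2\in\mathcal I$.

Write $U^2=\xi_k^2-tV$. Then $\xi_k^{2h}=\xi_k^{2h}-(tV)^h$ is a multiple of $U^2$. Every $f\in\mathcal L$ vanishing near $\{\xi_k=0\}$ is a multiple of $\xi_k^{2h}$ in $\mathcal L$. Hence $t^{k(k+1)}f\in\mathcal I$ for all such $f$.

Finally, let $f$ vanish near $Z_{k+1}$. Then $f(1-\varphi_\varepsilon)$ vanishes near $Z_k$. By compactness, $f\varphi_\varepsilon$ vanishes near $\{\xi_k=0\}$ when $\varepsilon$ is small. This proves (4.1) for $k+1$. ∎

## 5. Proof of Theorem B

### 5.1. A model of $\ell^p$

Fix $w$ with $1<w<2^{1/p}$. The induction will produce finite-dimensional $\ell^p$-spaces $F_n$. Put $K_1=\mathbb R$ and $K_{n+1}=K_n\oplus K_n\oplus F_n$, with the coordinatewise order and the norm
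$$|(u^+,u^-,f)|^p=\tfrac12|u^+|^p+\tfrac12|u^-|^p+|f|^p.$$
We also write $|\cdot|$ for the corresponding operator norms.

Identify $u\in K_n$ isometrically with $(u,u,0)\in K_{n+1}$. The map $(u^+,u^-,f)\mapsto\frac12(u^++u^-)$ is a contractive projection of $K_{n+1}$ onto $K_n$. Its kernel is
$$\Delta_n=\{(u,-u,f)\}\cong K_n\oplus_pF_n.$$
Give $\Delta_n$ the order of $K_n\oplus_pF_n$, and put $\Delta_0=K_1$. Define
$$X=\Big\{x=(d_n)_{n\ge0}:\ d_n\in\Delta_n,\ \ \|x\|^p=\sum_nw^{np}|d_n|^p<\infty\Big\}.$$
With the direct sum order, $X$ is lattice isometric to $\ell^p$. It is a dyadic Besov space written in Haar coordinates, in the spirit of [6].

For $x\in X$ put $x_n=d_0+\dots+d_{n-1}\in K_n$. The subspace $X_n=\Delta_0\oplus\dots\oplus\Delta_{n-1}$ of $X$ is the same vector space as $K_n$, but it has a different norm and a different order. Both are lattice isometric to finite-dimensional $\ell^p$-spaces.

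For any finite family of vectors $h_N\in K_{N+1}$ we have
$$\Big\|\sum_Nh_N\Big\|\le C_w\Big(\sum_Nw^{Np}|h_N|^p\Big)^{1/p},\qquad C_w=\frac{2w}{w-1}.\tag{5.1}$$
Indeed, the $\Delta_k$-component of the sum has $|\cdot|$-norm at most $2\sum_{N\ge k}|h_N|$, and (5.1) follows from Young's inequality for convolution with $(w^{-j})_{j\ge0}$.

Also $|h|\le C_w\|h\|$ for $h\in K_{n+1}$. So the two norms on $K_{n+1}$ are equivalent with constants that do not depend on $F_n$.

### 5.2. The induction

Fix numbers $0<\rho_1<\lambda_1<\rho_2<\lambda_2<\dots<1$. At stage $n$ we have real operators $T_n,V_n,W_n$ on $K_n$ with these properties.

**(I1)** $\sigma(T_n)\subset[0,\rho_n]$, and $T_n$ is unicellular at $0$.

**(I2)** $V_nT_nV_n^{-1}$ is positive and has norm at most $\rho_n$ on the lattice $K_n$. The same holds for $W_nT_nW_n^{-1}$ on the lattice $X_n$.

**(I3)** $|V_n^{\pm1}|$ and $\|W_n^{\pm1}\|$ are at most $\prod_{k<n}(1+\delta_k)\le2$.

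Put $\mathcal A_n=\mathcal A(T_n)$. A *solver of level $n$* is a compactly supported Lipschitz map $A$ from the complexification of $K_n$ to $\mathcal A_n$. Its *output* is the bounded Lipschitz map
$$\Psi_A(u)=A(u)u.$$
All Lipschitz constants refer to $|\cdot|$. Stage $n$ also includes a finite set $\mathcal S_n$ of solvers of level $n$.

Start with $T_1=0$, $V_1=W_1=I$ and $\mathcal S_1=\emptyset$.

*Choice of $\varepsilon_n$.* Take polynomials $f_A$, $A\in\mathcal A_n$, from Lemma 5, using the norm $|A|$. Choose $\varepsilon_n$ so that, for operators $S,Z$ on any Banach space,
$$\|S\|\le4,\ \ \|S-Z\|\le3\varepsilon_n\quad\Longrightarrow\quad\|f_A(S)-f_A(Z)\|\le|A|/n\quad(A\in\mathcal A_n).\tag{5.2}$$

*The new operator.* Apply Lemma 4 to $B=T_n$, with a small $\eta$ that will be restricted below. Put
$$F_n=F\oplus_p\mathbb R,\qquad M_n=M\oplus\lambda_n,\qquad T_{n+1}=B'\oplus\lambda_n.$$
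Then (I1) holds at stage $n+1$. For small $\eta$ we have, in both operator norms,
$$\|T_{n+1}-T_n\oplus T_n\oplus M_n\|\le\delta_n,\qquad\|M_n-D_n\|\le\delta_n,\qquad\|M_n\|\le1,\tag{5.3}$$
where $D_n$ is diagonal with entries in $[0,1]$. Note that $T_n\oplus T_n\oplus M_n$ has this same block form in the decomposition $X_{n+1}=X_n\oplus(K_n\oplus F_n)$.

*Positivity.* On the lattice $K_{n+1}$, conjugate $T_{n+1}$ by $V_n\oplus V_n\oplus I$. On the lattice $X_{n+1}$, conjugate it by $W_n\oplus V_n\oplus I$. In each case the result has the form $(A+E)\oplus\lambda_n$, where $A\ge0$, $\|A\|\le\rho_n+\eta$ and $\nu(E)=O(\eta)$. The implied constant depends only on $n$ and $w$.

Apply Lemma 2 with $\rho=(\rho_n+\lambda_n)/2$, $\lambda=\lambda_n$, and $\varepsilon\le\delta_n$ so small that $(1+\varepsilon)^2\lambda_n\le\rho_{n+1}$. For small $\eta$ it gives operators $R_1,R_0$ such that
$$V_{n+1}=R_1(V_n\oplus V_n\oplus I),\qquad W_{n+1}=R_0(W_n\oplus V_n\oplus I)\tag{5.4}$$
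satisfy (I2) and (I3), and $\|R_0^{\pm1}-I\|\le\delta_n$.

*Old solvers.* We claim that, for small $\eta$, every $A\in\mathcal S_n$ has a *successor* $A'$ of level $n+1$ with
$$\begin{gathered}\sup|A'|\le(1+\delta_n)\sup|A|,\qquad\operatorname{Lip}\Psi_{A'}\le\operatorname{Lip}\Psi_A+\delta_n,\\ |\Psi_{A'}(u)-\Psi_A(u)|\le\delta_n\qquad(u\in K_n,\ |u|\le1).\end{gathered}\tag{5.5}$$

The non-zero positive powers of $T_n\Pi_{T_n}$ form a basis of $\mathcal A_n$. Taking powers of the two approximants in Lemma 4(b), we get a linear map $\Phi:\mathcal A_n\oplus\mathcal A_n\to\mathcal A_{n+1}$ with
$$|\Phi(B_1,B_2)-B_1\oplus B_2\oplus0|\le\eta'\max(|B_1|,|B_2|).$$
Here $\eta'\to0$ as $\eta\to0$, independently of $\dim F_n$. For $r\ge1$ put $\chi(u)=\min(1,(2-|u|/r)_+)$ and
$$A'(u)=\chi(u)\,\Phi\big(A(u^+),A(u^-)\big).$$
Then
$$\Psi_{A'}(u)=\chi(u)\big(\Psi_A(u^+),\Psi_A(u^-),0\big)+e(u),\qquad e(0)=0.$$
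By the definition of $|\cdot|$, the first term has Lipschitz constant at most $\operatorname{Lip}\Psi_A+r^{-1}\sup|\Psi_A|$. The map $u\mapsto\chi(u)u$ is bounded by $2r$ and is $3$-Lipschitz, so
$$\operatorname{Lip}e\le\eta'\big(3\sup|A|+4r\operatorname{Lip}A\big).$$
Choosing first $r$ large and then $\eta$ small gives (5.5) for all members of the finite set $\mathcal S_n$. We now fix $\eta$, and with it $T_{n+1}$.

*New solvers.* Let $\mathcal B_n$ be a finite $1/n$-net in the complex unit ball of $(K_n,|\cdot|)$. For each $b\in\mathcal B_n$ we construct a solver $A$ of level $n+1$ with
$$\operatorname{Lip}\Psi_A\le9+\delta_n,\qquad|\Psi_A(u)-(0,b,0)|\le\delta_n\ \text{ if }|u|\le1\text{ and }|u^+|\ge\tfrac12.\tag{5.6}$$

The function
$$\psi(u)=\min\big(1,(4|u^+|-1)_+\big)\,\min\big(1,(2-|u|)_+\big)$$
is $9$-Lipschitz. It equals $1$ on the set in (5.6), and it vanishes outside the compact set
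$$\mathcal K=\{u:|u^+|\ge\tfrac14,\ |u|\le2\}.$$

Identify the generalized kernel of $T_{n+1}$ with $\mathbb C[t]/(t^h)$, so that $T_{n+1}$ acts on it as multiplication by $t$. Put $\Xi(u)=\Pi_{T_{n+1}}u$. By Lemma 4(c), the first $m$ coefficients of $\Xi$ have no common zero on $\mathcal K$, and $(0,b,0)=t^{m^2+1}\beta(t)$ for some polynomial $\beta$.

Lemma 6 gives a Lipschitz map $G:\mathcal K\to\mathbb C[t]/(t^h)$ such that $G\Xi-t^{m^2}$ has arbitrarily small Lipschitz norm. Let $A(u)\in\mathcal A_{n+1}$ be $\Pi_{T_{n+1}}$ followed by multiplication by $\psi(u)\,t\beta\,G(u)$, with $A(u)=0$ off $\mathcal K$. Then
$$\Psi_A-\psi\cdot(0,b,0)=\psi\,t\beta\,(G\Xi-t^{m^2}).$$
For any Lipschitz map $g$ on $\mathcal K$, the extension of $\psi g$ by zero has Lipschitz constant at most $\operatorname{Lip}g+9\sup|g|$. Hence $A$ is a solver, and the displayed error can be made $\delta_n$-Lipschitz. It vanishes at $0$, so (5.6) follows.

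Let $\mathcal S_{n+1}$ consist of the successors and these new solvers. This completes the induction.

### 5.3. The limit operator

On $X=X_n\oplus\bigoplus_{k\ge n}\Delta_k$ define
$$T^{[n]}=T_n\oplus\bigoplus_{k\ge n}(T_k\oplus M_k),\qquad W^{[n]}=W_n\oplus\bigoplus_{k\ge n}(V_k\oplus I).$$
By (I2), (I3) and (5.3), $\|T^{[n]}\|\le4$, and $T^{[n]}$ converges in norm to an operator $T$ with $\|T-T^{[n]}\|\le\varepsilon_n$. By (5.4), the operators $W^{[n]}$ and their inverses converge in norm, so $W=\lim W^{[n]}$ is invertible.

By (I2), each $W^{[n]}T^{[n]}(W^{[n]})^{-1}$ is positive and block diagonal with finite blocks. Hence
$$WTW^{-1}\ge0.$$
It remains to prove that $T$ is transitive. We first show that
$$\|f_B(T)x-Bx_N\|\le|B|\Big(\frac{\|x\|}N+\|x-x_N\|\Big)\qquad(B\in\mathcal A_N,\ x\in X).\tag{5.7}$$

Fix $N$. Put $Z_N=T_N$ and $Z_{k+1}=Z_k\oplus Z_k\oplus D_k$ for $k\ge N$. By (5.3), $|T_k-Z_k|\le2\varepsilon_N$. So the operator
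$$Z=T_N\oplus\bigoplus_{k\ge N}(Z_k\oplus D_k)$$
on $X$ satisfies $\|T-Z\|\le3\varepsilon_N$.

On $X_N$ we have $f_B(Z)=B$. On the remaining coordinates, $Z$ is isometrically an $\ell^p$-direct sum of copies of $T_N$ acting on $(K_N,|\cdot|)$ and of scalars in $[0,1]$. There $f_B(Z)$ has norm at most $|B|$, by Lemma 5. Now (5.2) gives (5.7).

### 5.4. Transitivity

Let $Y\ne\{0\}$ be a closed $T$-invariant subspace of the complexification of $X$, and take $0\ne x\in Y$. The numbers $|x_n|$ increase to a finite non-zero limit, since the projections are contractive and $\sum|d_n|<\infty$. Rescale $x$ so that this limit is $1$. Since $|x_{n+1}^+-x_n|\le|d_n|\to0$, we have $|x_{n+1}^+|\ge\frac12$ for all large $n$.

**Step 1.** We show that
$$\max_{b\in\mathcal B_n}\operatorname{dist}_X\big((0,b,0),Y\big)\longrightarrow0.\tag{5.8}$$

Fix a large $n$ and $b\in\mathcal B_n$. Let $A_{n+1}$ be the solver from (5.6), and let $A_{n+2},A_{n+3},\dots$ be its successive successors. By (5.5), their outputs $\Psi_N$ are all $10$-Lipschitz, and $\sup_N\sup_u|A_N(u)|<\infty$. Put
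$$z_N=\Psi_N(x_N)=A_N(x_N)x_N.$$
By (5.7) with $B=A_N(x_N)$, we have $\operatorname{dist}_X(z_N,Y)\to0$ as $N\to\infty$.

By (5.6), $|z_{n+1}-(0,b,0)|\le\delta_n$. For $N>n$, (5.5) gives
$$|z_{N+1}-z_N|\le|\Psi_{N+1}(x_{N+1})-\Psi_{N+1}(x_N)|+|\Psi_{N+1}(x_N)-\Psi_N(x_N)|\le10|d_N|+\delta_N.$$
Summing these increments with (5.1) and letting $N\to\infty$, we get
$$\operatorname{dist}_X\big((0,b,0),Y\big)\le C_w\Big(10\|x-x_{n+1}\|+\sum_{N\ge n}w^N\delta_N\Big).$$
The right side does not depend on $b$, and it tends to zero because $w<2$ and $\delta_N\le4^{-N}$. This proves (5.8).

**Step 2.** Suppose that $0\ne y\in X^*$ annihilates $Y$. Put
$$a_n=\sup\{|y(u)|:u\in K_n,\ |u|\le1\}.$$
This sequence is non-decreasing and eventually positive. By (5.1), $a_n\le C_ww^n\|y\|$.

Choose $b\in\mathcal B_n$ with $|y(b)|\ge(1-1/n)a_n$. In $K_{n+1}$ we have
$$b=(b,0,0)+(0,b,0),\qquad|(b,0,0)|\le2^{-1/p}.$$
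By (5.8), $y(0,b,0)=o(1)$. Therefore
$$a_{n+1}\ge2^{1/p}\big((1-1/n)a_n-o(1)\big).$$
It follows that $\liminf a_{n+1}/a_n\ge2^{1/p}>w$, which contradicts $a_n=O(w^n)$.

Hence $Y$ is the whole space. So $WTW^{-1}$ is a positive transitive operator on the lattice $X\cong\ell^p$.

### 5.5. The space $c_0$

Take $p=1$. By Section 5.3, the operator $WTW^{-1}$ on $\ell^1$ is a norm limit of non-negative block diagonal matrices with finite blocks. Their transposes act on $c_0$ and converge in norm to a positive operator $S$ with $S^*=WTW^{-1}$.

If $S$ had a non-trivial closed invariant subspace, its annihilator would be a non-trivial closed invariant subspace of $S^*$. So $S$ is transitive, and Theorem B is proved. ∎
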